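\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}{Definition}
\newtheorem{nota}{Notation}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\vep}{\varepsilon}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\set}[1]{\{#1\}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\diag}{diag}
\newcommand{\loc}{\mathrm{loc}}

\begin{document}

\title[Blow-up of the critical norm]{Blow-up of the critical norm for the complex Ginzburg--Landau equation and other gradient systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the scaling invariant norm $L^{n(p-1)/2}$ is unbounded for every blow-up solution of the complex Ginzburg--Landau equation $\partial_t u=e^{i\theta}(\Delta u+|u|^{p-1}u)$, $|\theta|<\pi/2$, provided that $p>1+2/n$ is not the Sobolev exponent.
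No symmetry and no bound on the blow-up rate are assumed.
The same holds for homogeneous gradient systems with unequal diffusion coefficients.
The known proofs for the scalar heat equation rest on the Giga--Kohn monotonicity formula, which is not available here.
We deduce the result from a Liouville theorem for ancient solutions with bounded critical norm.

\noindent{\bf keywords:} complex Ginzburg--Landau equation, critical norm, blow-up, Liouville theorem
\end{abstract}

\maketitle

\section{Introduction}
\label{S1}

This paper deals with the complex Ginzburg--Landau equation
\begin{equation}
\label{E11}
\partial_t u=e^{i\theta}\big(\Delta u+|u|^{p-1}u\big),\qquad |\theta|<\frac{\pi}{2},
\end{equation}
in $n\ge1$ space dimensions, and more generally with the system
\begin{equation}
\label{E12}
\partial_t u=A\big(\Delta u+F(u)\big)
\end{equation}
for a function $u$ with values in $\C^d$.
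Here $A=\diag(a_1,\dots,a_d)$ with $\re a_j>0$.
The nonlinearity $F$ is the gradient, on $\C^d=\R^{2d}$, of a real $C^2$ function $W$ satisfying $W(\lambda z)=\lambda^{p+1}W(z)$ for $\lambda>0$.
No sign is imposed on $W$.
The real system $\partial_t v=D\Delta v+\nabla W(v)$, with a positive diagonal matrix $D$, takes the form \eqref{E12} after the substitution $u=D^{1/2}v$.

Equation \eqref{E11} joins the semilinear heat equation, $\theta=0$, to the focusing Schr\"odinger equation, $\theta=\pi/2$.
Cazenave--Dickstein--Weissler \cite{CDW} showed that its solutions of negative energy blow up in finite time.
Put
\[
\beta=\frac1{p-1},\qquad q=\frac{n(p-1)}2 .
\]
The transformation
\begin{equation}
\label{E13}
u(x,t)\to\lambda^{2\beta}u(x_0+\lambda x,\,t_0+\lambda^2t)
\end{equation}
preserves both \eqref{E12} and the $L^q$ norm.
If $s>q>1$, the $L^s$ norm controls the time of existence, so it must diverge at a blow-up time.
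This reasoning breaks down at $s=q$, and the critical norm problem asks whether a solution can blow up while its $L^q$ norm stays bounded.

For the heat equation the problem was raised by Brezis--Cazenave \cite{BC}.
Escauriaza--Seregin--\v{S}ver\'ak \cite{ESS} solved its counterpart for the Navier--Stokes equations by rescaling and backward uniqueness.
Mizoguchi--Souplet \cite{MS} proved that the critical norm of a solution of the heat equation diverges whenever the blow-up is of type I, that is, $\norm{u(t)}_\infty\le C(T-t)^{-\beta}$.
By Giga--Matsui--Sasayama \cite{GMS}, this covers all solutions on $\R^n$ when $(n-2)p<n+2$.
Miura--Takahashi \cite{MT1} proved that the critical norm is unbounded when $(n-2)p>n+2$, and later \cite{MT2} that it tends to infinity.
The Sobolev exponent is a true exception: Schweyer \cite{S} constructed blow-up solutions with bounded critical norm for $n=4$, $p=3$.
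At the Schr\"odinger end, Merle--Rapha\"el \cite{MR} treated radial solutions with $p$ between the mass-critical and the energy-critical powers.

The unconditional results for the heat equation depend on the monotonicity formula of Giga--Kohn \cite{GK1}, which yields the type I bound below the Sobolev exponent and an $\vep$-regularity theorem above it.
That formula uses a positive Gaussian weight matched to the diffusion coefficient.
There is no such weight if the coefficient is not real, or if two components diffuse at different rates.
To our knowledge the critical norm problem has remained open in both situations.
We settle it under the assumption
\begin{equation}
\label{E14}
p>1+\frac2n,\qquad (n-2)p\ne n+2,
\end{equation}
whose first half says that $q>1$.

\begin{nota}
We write $\norm{\cdot}_s$ for the norm of $L^s(\R^n)$ and $|E|$ for the Lebesgue measure of $E$.
The ball of radius $R$ about the origin is $B_R$, and $Q_R=B_R\times(-R^2,R^2)$.
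We call \eqref{E13} the rescaling of $u$ by $\lambda$ at $(x_0,t_0)$.
The power $p$ is subcritical if $(n-2)p<n+2$, or equivalently $q<p+1$, and supercritical if the reverse strict inequality holds.
\end{nota}

Our main result is a Liouville theorem.

\begin{thm}
\label{MR1}
Assume \eqref{E14}.
If $u$ is a bounded solution of \eqref{E12} in $\R^n\times(-\infty,0]$ and
\[
\sup_{t\le0}\norm{u(t)}_q<\infty,
\]
then $u=0$.
\end{thm}

From it we obtain an a priori estimate, and with it the blow-up of the critical norm.
In the next theorem $\Omega$ is either $\R^n$ or a smooth bounded domain.
In the second case we impose $u=0$ on $\partial\Omega$ and assume that $W$ is even, as it is for \eqref{E11}.

\begin{thm}
\label{MR2}
Assume \eqref{E14}.
Let $0<T\le\infty$, and let $u$ be a classical solution of \eqref{E12} in $\Omega\times(0,T)$ which is bounded in $\Omega\times(0,T')$ for every $T'<T$.
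If $\norm{u(t)}_{L^q(\Omega)}\le M$ for $0<t<T$, then
\begin{equation}
\label{E15}
\norm{u(t)}_{L^\infty(\Omega)}\le C(1+t^{-\beta}),\qquad 0<t<T,
\end{equation}
where $C$ depends only on $M$, $\Omega$ and the equation.
The term $1$ can be omitted if $\Omega=\R^n$.
In particular, every solution which becomes unbounded as $t\to T$ satisfies
\begin{equation}
\label{E16}
\limsup_{t\to T}\norm{u(t)}_{L^q(\Omega)}=\infty .
\end{equation}
\end{thm}

At the Sobolev exponent the Aubin--Talenti function is a steady state of \eqref{E11} in $L^q$, so Theorem \ref{MR1} fails there for every $\theta$.
We do not know whether the upper limit in \eqref{E16} is always a limit.

We argue with a counterexample of least norm, following Kenig--Merle \cite{KM} and, in the parabolic setting, Kenig--Koch \cite{KK}.
There are two main difficulties.
First, for supercritical $p$ the counterexample may have infinite energy.
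We rescale it at the \emph{largest} length at which a level set is not small; the same kind of scaled measure of level sets appears in the regularity criterion of Choe--Wolf--Yang \cite{CWY}.
Duhamel's formula then improves the spatial decay of the limit, in the spirit of Killip--Visan \cite{KV}, and the unweighted energy inequality becomes usable.
This shows that the counterexample is of type I.
Second, the backward uniqueness theorem of \cite{ESS} concerns the real heat operator.
We replace it by Lemma \ref{L25}, whose proof exploits the superlinearity of $F$ through analytic continuation in the frequency variable.

\section{Preliminaries}
\label{S2}

From now on \eqref{E14} is in force.

\begin{nota}
We write $X\lesssim Y$ for $X\le CY$, where $C$ may depend on the equation and on the bounds assumed in the statement at hand.
The weak Lebesgue quasi-norm is $\norm{f}_{s,w}=\sup_{h>0}h\,|\set{|f|>h}|^{1/s}$.
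We say that $f_k\to0$ in measure if $|\set{x\in\R^n:|f_k|>h}|\to0$ for every $h>0$.
\end{nota}

We fix some exponents.
For subcritical $p$ let $r=\max\set{2,q}$ and $\sigma=2p$.
For supercritical $p$ let $\sigma=q$, and choose $r_0$ and $r$ with
\[
\max\Big\{2,\frac n{n-2}\Big\}<r_0<r<\frac{2n}{n-2}.
\]
In both cases
\begin{equation}
\label{E21}
2\le r<p+1<\sigma,\qquad (n-2)r<2n,\qquad \sigma\ge q .
\end{equation}

The kernel of $S(t)=e^{tA\Delta}$ is bounded by $C\Gamma_t$, where $\Gamma_t(x)=t^{-n/2}e^{-c|x|^2/t}$, and its first and second derivatives are bounded by $Ct^{-1/2}\Gamma_t$ and $Ct^{-1}\Gamma_t$.
Thus $S(t)$ has the same Lebesgue estimates as the heat semigroup.

\begin{defn}
A solution on a time interval $I$ is a function $u$, bounded on $I$ with values in $L^s(\R^n)$ for some $s\in[p,\infty]$, such that
\begin{equation}
\label{E22}
u(t)=S(t-t_0)u(t_0)+\int_{t_0}^tS(t-\tau)AF(u(\tau))\,d\tau
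\end{equation}
for all $t_0<t$ in $I$.
\end{defn}

\begin{rem}
\label{R21}
We use the following standard facts about bounded solutions.
For them, \eqref{E22} is equivalent to \eqref{E12} in the classical or the distributional sense.
A uniformly bounded sequence of solutions has a subsequence which converges to a solution, locally uniformly away from the initial time.
A bounded solution in $L^\infty(I;L^q)$ is continuous with values in $L^q$.
Finally, \eqref{E22} gives $\norm{u(t_1)}_\infty\le C_0\norm{u(t)}_\infty$ whenever $0\le t_1-t\le c_0\norm{u(t)}_\infty^{1-p}$.
Hence, if $u$ is a bounded solution on $(-\infty,t_1]$ with $t_1\le0$ and $u(t_1)\ne0$, there is $c>0$ such that
\begin{equation}
\label{E23}
\norm{u(t)}_\infty\ge c|t|^{-\beta}\qquad\text{for } t\le\min\set{t_1,-1}.
\end{equation}
\end{rem}

We also need compactness for sequences which are not uniformly bounded.

\begin{lem}
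\label{L21}
Let $u_k$ be solutions on $(-\infty,T_k]$ with $\norm{u_k(t)}_\sigma\le M$, where $0\le T_k\to T\in[0,\infty]$.
\begin{enumerate}
\item[(i)] There are a subsequence and a solution $u$ on $\set{t\in\R:t\le T}$ such that $u_k(t_k)\to u(t)$ in $H^1_{\loc}\cap L^{p+1}_{\loc}$ whenever $t_k\le T_k$ and $t_k\to t\in\R$.
\item[(ii)] If $u_k(0)$ does not tend to zero in measure, then after translating each $u_k$ in space we can arrange that $u(0)\ne0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\rho=\max\set{2,\sigma/p}$ and $\vartheta=\frac12-\frac n2(\frac p\sigma-\frac1\rho)$.
Either $\vartheta=\frac12$, or $p$ is supercritical and $\vartheta=\frac{n-2}4-\beta$.
So $\vartheta>0$.
For $0<\delta\le1$, formula \eqref{E22} gives
\begin{equation}
\label{E24}
\norm{S(\delta)u_k(t-\delta)}_{W^{2,\infty}}\le C_\delta,\qquad
\norm{u_k(t)-S(\delta)u_k(t-\delta)}_{W^{1,\rho}}\lesssim\delta^\vartheta .
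\end{equation}
Thus all the functions $u_k(t)$ lie in one compact subset of $H^1_{\loc}$.
By the equation, their integrals against a test function are uniformly Lipschitz in $t$.
The Arzel\`a--Ascoli theorem gives convergence in $H^1_{\loc}$, and hence in $L^{p+1}_{\loc}$ because $\sigma>p+1$.
Then $F(u_k(t))\to F(u(t))$ weakly in $L^{\sigma/p}$, so \eqref{E22} passes to the limit.

For (ii), suppose that $|\set{|u_k(0)|>h}|\ge\eta>0$ along a subsequence.
Let $f_k(x)$ be the mean of $u_k(0)$ over $x+B_\ell$.
By \eqref{E24} with $\delta=1$, the difference $u_k(0)-f_k$ is $O(\ell)$ in $L^\infty+L^\rho$.
For a small fixed $\ell$, its modulus therefore exceeds $h/2$ only on a set of measure less than $\eta$.
Hence $|f_k(x_k)|\ge h/2$ at some point $x_k$, which we move to the origin.
\end{proof}

For $f\ge0$ define
\[
\cG f(t)=\int_0^\infty\Gamma_\tau*f(t-\tau)\,d\tau .
\]
If a solution is defined for all sufficiently negative times and is bounded in $L^q$, then letting $t_0\to-\infty$ in \eqref{E22} gives
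\begin{equation}
\label{E25}
|u|\le C\,\cG(|u|^p),
\end{equation}
with $C$ depending only on the equation.
The next estimate and its proof are due to Meyer \cite{M}.

\begin{lem}
\label{L22}
If $1<\rho<s<\infty$ and $\frac1\rho=\frac1s+\frac2n$, then
\[
\sup_t\norm{\cG f(t)}_{s,w}\lesssim\sup_t\norm{f(t)}_{\rho,w}.
\]
\end{lem}

\begin{proof}
Let the supremum on the right be $1$.
The integral over $\tau>\tau_0$ is at most $C\tau_0^{-n/(2s)}$, and we choose $\tau_0$ so that this equals $h/2$.
The integral over $\tau<\tau_0$ has weak $L^\rho$ norm at most $C\tau_0$.
Hence $|\set{\cG f(t)>h}|\lesssim(\tau_0/h)^\rho\lesssim h^{-s}$.
\end{proof}

The gradient structure enters only through the next two lemmas.

\begin{lem}
\label{L23}
Let $u$ be a bounded solution on a closed interval $I$.
Then for every $R>0$
\begin{equation}
\label{E26}
\iint_{Q_R}|\partial_tu|^2\le C\iint_{Q_{3R}}\Big(\frac{|u|^2}{R^4}+\frac{|u|^{p+1}}{R^2}\Big)+C\mathcal B_R ,
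\end{equation}
where the time integrals are restricted to $I$, the constant depends only on the equation, and
\[
\mathcal B_R=\sum_{t\in\partial I,\ |t|<9R^2}\int_{B_{3R}}\Big(\frac{|u(t)|^2}{R^2}+|\nabla u(t)|^2+|u(t)|^{p+1}\Big)dx .
\]
\end{lem}

\begin{proof}
Let $0\le\phi\le1$ be a smooth space-time cut-off function.
Multiply the $j$-th equation by $\phi^2\bar u_j$ and take real parts.
Young's inequality gives
\[
\iint\phi^2|\nabla u|^2\lesssim\iint\Big((|\partial_t\phi|+|\nabla\phi|^2)|u|^2+\phi^2|u|^{p+1}\Big)+\sum_{t\in\partial I}\int\phi^2|u|^2dx .
\]
Next, multiply the energy identity
\[
\sum_j\re(a_j^{-1})|\partial_tu_j|^2+\partial_t\Big(\frac12|\nabla u|^2-W(u)\Big)=\divv\re\sum_j\partial_t\bar u_j\nabla u_j
\]
by $\phi^2$.
Since $\re(a_j^{-1})>0$, we obtain, with $E=|\nabla u|^2+|u|^{p+1}$,
\[
\iint\phi^2|\partial_tu|^2\lesssim\iint(|\partial_t\phi|+|\nabla\phi|^2)E+\sum_{t\in\partial I}\int\phi^2E\,dx .
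\]
Use the second inequality with a cut-off between $Q_R$ and $Q_{2R}$, and the first with a cut-off between $Q_{2R}$ and $Q_{3R}$.
\end{proof}

\begin{lem}
\label{L24}
Let $u$ be a solution on $\R$ which is bounded in $L^r\cap L^\sigma$ and satisfies \eqref{E26} with $\mathcal B_R=0$ for every $R$.
Then $u=0$.
\end{lem}

\begin{proof}
By H\"older's inequality and \eqref{E21},
\begin{equation}
\label{E27}
R^{-2}\int_{B_R}|f|^2dx\lesssim R^{n-2-2n/r}\norm{f}_r^2\to0\qquad\text{as }R\to\infty .
\end{equation}

First let $w\in H^1_{\loc}\cap L^r\cap L^\sigma$ solve $\Delta w+F(w)=0$.
Then $w\in L^s_{\loc}$ for all $s<\infty$.
For $n\le2$ this is the Sobolev embedding.
For $n\ge3$ it is the Brezis--Kato theorem \cite{BK} on $H^1_{\loc}$ solutions of $|\Delta w|\le V|w|$ with $V\in L^{n/2}_{\loc}$, applied with $V=C|w|^{p-1}$.
Hence $w\in C^2$.
Testing the equation with $\phi^2\bar w$ and using \eqref{E27}, we find $\nabla w\in L^2$ and
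\[
\int|\nabla w|^2dx=(p+1)\int W(w)\,dx .
\]
The Pohozaev identity reads $\frac{n-2}2\int|\nabla w|^2dx=n\int W(w)\,dx$.
As $(n-2)(p+1)\ne2n$, it follows that $w=0$.

Now let $R\to\infty$ in \eqref{E26}.
By \eqref{E27},
\begin{equation}
\label{E28}
\iint_{\R^{n+1}}|\partial_tu|^2\lesssim\limsup_{R\to\infty}R^{-2}\int_{-9R^2}^{9R^2}\norm{u(t)}_{p+1}^{p+1}dt<\infty .
\end{equation}
We claim that $u(t)\to0$ in measure as $|t|\to\infty$.
Otherwise Lemma \ref{L21} gives translates $u(x+x_k,t+t_k)$, with $|t_k|\to\infty$, which converge to a nonzero solution.
By \eqref{E28} this solution does not depend on time, which we have just excluded.
Since $r<p+1<\sigma$, the claim implies $\norm{u(t)}_{p+1}\to0$.
So the upper limit in \eqref{E28} is zero, $u$ does not depend on time, and $u=0$.
\end{proof}

Our last tool takes the place of backward uniqueness.
Its proof is given in Appendix \ref{SA}.

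\begin{lem}
\label{L25}
Let $v$ be a classical solution of \eqref{E12} in $\R^n\times(-\infty,0)$ with
\begin{equation}
\label{E29}
|v(x,t)|\le|t|^{-\beta}\,\omega\big(|x|/|t|^{1/2}\big),
\end{equation}
where $\omega$ is bounded, nonincreasing, and tends to zero at infinity.
If $v(t)\to0$ in the sense of distributions as $t\to0$, then $v=0$.
\end{lem}

\section{Proof of Theorem \ref{MR1}}
\label{S3}

For supercritical powers the key point is the following lemma.

\begin{lem}
\label{L31}
Let $p$ be supercritical.
There is $\vep_0>0$, depending only on the equation, with the following property.
Let $t_k^-\le0\le t_k^+$, and let $u_k$ be bounded solutions on $(-\infty,t_k^+]$ with $\sup_{k,t}\norm{u_k(t)}_q<\infty$ and
\begin{equation}
\label{E31}
h^q\,|\set{|u_k(t)|>h}|\le\vep_0\qquad\text{for }0<h<1,\quad t_k^-\le t\le t_k^+ .
\end{equation}
Assume, for each of the two signs, that either $|t_k^\pm|\to\infty$ or $u_k(t_k^\pm)\to0$ in measure.
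Then $u_k(0)\to0$ in measure.
\end{lem}

\begin{proof}
Suppose not.
The hypotheses are invariant under translations in space.
By Lemma \ref{L21} we may therefore assume that $t_k^\pm\to t^\pm\in[-\infty,\infty]$ and that $u_k$ converges to a solution $u$ with $u(0)\ne0$.
If $t^\pm$ is finite, then $u(t^\pm)=0$, and $u_k(t_k^\pm)\to0$ in $H^1_{\loc}\cap L^{p+1}_{\loc}$.
Redefine $u$ to be zero for $t<t^-$ and for $t>t^+$.
It is then a solution on $\R$, bounded in $L^q$.
Apply Lemma \ref{L23} to $u_k$ on $[t_k^-,t_k^+]$.
For fixed $R$ the terms $\mathcal B_R$ tend to zero, so $u$ satisfies \eqref{E26} with $\mathcal B_R=0$.
By Fatou's lemma, $u$ also satisfies the inequality in \eqref{E31} for all $t\in\R$.

We show that $u$ is bounded in $L^r$.
By \eqref{E25},
\[
|u|\le\cG(V|u|)+\cG g,\qquad V=C|u|^{p-1}1_{\set{|u|\le1}},\quad g=C|u|^p1_{\set{|u|>1}} .
\]
From \eqref{E31} we get $\norm{V(t)}_{n/2,w}\le C\vep_0^{2/n}$.
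Both $q$ and $r_0$ exceed $n/(n-2)$.
Hence, by Lemma \ref{L22} and H\"older's inequality in weak spaces, the operator $\mathcal Tf=\cG(Vf)$ has norm at most $1/2$ on $L^\infty_tL^{q,w}_x$ and on $L^\infty_tL^{r_0,w}_x$ if $\vep_0$ is small.
Here these spaces are given equivalent Banach norms.
Iteration yields
\[
|u|\le\mathcal T^N|u|+\sum_{j<N}\mathcal T^j\cG g ,
\]
and the first term tends to zero in $L^\infty_tL^{q,w}_x$ as $N\to\infty$.
The function $g$ is bounded in $L^1\cap L^{q/p}$, and $\frac pq<\frac1{r_0}+\frac2n<1$.
So $\cG g$, and with it $u$, belongs to $L^\infty_tL^{r_0,w}_x$.
Since $r_0<r<q$, interpolation shows that $u$ is bounded in $L^r$.
Lemma \ref{L24} now gives $u=0$, a contradiction.
\end{proof}

We turn to Theorem \ref{MR1}, which we prove by contradiction in six steps.

\begin{itemize}
\item[\textbf{Step 1)}]
Let $\cA$ be the set of nonzero bounded solutions on $(-\infty,0]$ which are bounded in $L^q$.
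Suppose that $\cA$ is not empty, and put
\[
K=\inf_{u\in\cA}\ \sup_{t\le0}\norm{u(t)}_q .
\]
Take a minimizing sequence.
Rescale each member at a point where its modulus is at least half of its supremum, and restrict it to $t\le0$.
This gives $|u_k|\le1$ and $|u_k(0,0)|\ge1/2$.
By Remark \ref{R21} and Fatou's lemma, a subsequence converges to some $U\in\cA$ with
\[
U(0)\ne0,\qquad \sup_{t\le0}\norm{U(t)}_q=K .
\]
In Steps 2--4 we prove the type I bound
\begin{equation}
\label{E32}
\norm{U(t)}_\infty\le C|t|^{-\beta},\qquad t<0 .
\end{equation}

\item[\textbf{Step 2)}]
Let $p$ be subcritical.
We use the doubling argument of Pol\'a\v{c}ik--Quittner--Souplet \cite{PQS}.
Put $g(t)=\norm{U(t)}_\infty^{p-1}$.
If \eqref{E32} fails, then for each $k$ there is $t$ with $|t|g(t)>2k$.
If some $t'$ with $|t'-t|\le k/g(t)$ has $g(t')>2g(t)$, then $|t'|g(t')>2k$ as well, and we replace $t$ by $t'$.
Since $g$ is bounded, this process stops at a time $t_k$.

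Choose $x_k$ with $|U(x_k,t_k)|\ge\frac12\norm{U(t_k)}_\infty$.
The rescalings of $U$ by $g(t_k)^{-1/2}$ at $(x_k,t_k)$ are bounded by $2^\beta$ for $|t|\le k$.
A subsequence converges to a nonzero solution on $\R$ which is bounded in $L^q\cap L^\infty$, and hence in $L^r\cap L^\sigma$.
This contradicts Lemmas \ref{L23} and \ref{L24}.

\item[\textbf{Step 3)}]
In this step and the next, $p$ is supercritical.
For $t_0\le t\le0$ let $X(t)=\sup_{t_0\le s\le t}\norm{U(s)}_{q,w}$.
This function is continuous, and \eqref{E22} and Lemma \ref{L22} give
\[
X(t)\le C\norm{U(t_0)}_{q,w}+CX(t)^p .
\]
Fix a sufficiently small $\vep\le\vep_0$.
If $\norm{U(t_0)}_{q,w}\le\vep^{1/q}$, then $X(0)\le2C\vep^{1/q}$.
Suppose that this happens for arbitrarily negative $t_0$.
Then $Y=\sup_{t\le0}\norm{U(t)}_{q,w}$ is at most $2C\vep^{1/q}$, while \eqref{E25} gives $Y\le CY^p$.
Thus $U=0$, which is false.
After restricting $U$ to earlier times and shifting time, we may therefore assume that $\norm{U(t)}_{q,w}^q>\vep$ for all $t\le0$.
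The properties in Step 1 are retained.

We can now define the length
\[
\ell(t)=\sup\Big\{\lambda>0:\ \lambda^{-n}\,\big|\set{|U(t)|>\lambda^{-2\beta}}\big|>\vep\Big\}>0 .
\]
It is bounded on compact time intervals.
Indeed, $U$ is continuous in $L^q$, so
\begin{equation}
\label{E33}
h^q\,|\set{|U(t)|>h}|\le\int\min\set{|U(t)|,h}^qdx\to0\qquad\text{as }h\to0,
\end{equation}
uniformly on such intervals.

Suppose that $\ell\le\lambda_k$ on a compact interval $I_k$, and that $\ell(t_k)\ge\lambda_k/2$ for some $t_k\in I_k$.
Let $u_k$ be the rescaling of $U$ by $\lambda_k$ at $(0,t_k)$.
Since $2\beta q=n$, it satisfies \eqref{E31} on the rescaled interval, and
\begin{equation}
\label{E34}
|\set{|u_k(0)|>1}|\ge4^{-n}\vep .
\end{equation}

It follows that there is $N>0$ with this property: whenever $t+N\ell(t)^2\le0$, there is $t'$ with
\begin{equation}
\label{E35}
|t'-t|\le N\ell(t)^2,\qquad \ell(t')>2\ell(t).
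\end{equation}
Indeed, if this fails for $N=k$ at a time $t_k$, take $\lambda_k=2\ell(t_k)$ and $t_k^\pm=\pm k/4$.
Then \eqref{E34} contradicts Lemma \ref{L31}.

We deduce that
\begin{equation}
\label{E36}
L(s):=\sup_{s\le t\le0}\ell(t)\ge\Big(\frac{|s|}{4N}\Big)^{1/2}\qquad\text{for all }s<0 .
\end{equation}
Suppose not, and apply \eqref{E35} repeatedly, starting from $t=s/2$.
As long as the times obtained lie in $[s,0]$, the numbers $N\ell(t)^2$ add up to at most $\frac43NL(s)^2\le|s|/3$.
So the process can be continued and never leaves $[s,0]$.
But $\ell$ at least doubles at each step, which contradicts $L(s)<\infty$.

\item[\textbf{Step 4)}]
Let $m(t)=\sup_{s\le t}\norm{U(s)}_\infty$.
If \eqref{E32} fails, there are $t_k\to-\infty$ with $|t_k|^\beta m(t_k)\to\infty$.
Let $U_k$ be the rescaling of $U$ by $m(t_k)^{-1/(2\beta)}$ at a point, not later than $t_k$, where $|U|\ge m(t_k)/2$.
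Along a subsequence, $U_k$ converges locally uniformly for $t\le0$ to some $v\in\cA$.

Let $\eta>0$.
By the definition of $K$, there are $\tau\le0$, $\delta>0$, and a bounded set $E$ on which $|v(\tau)|>2\delta$, such that $\int_E|v(\tau)|^qdx>K^q-\eta$.
Since $\norm{U_k(\tau)}_q\le K$, we have for large $k$
\[
\int_{\set{|U_k(\tau)|\le\delta}}|U_k(\tau)|^qdx\le\eta .
\]
Return to the original variables and let $\eta\to0$ along a diagonal subsequence.
We obtain times $s_k\le t_k$ and heights $h_k$ with
\begin{equation}
\label{E37}
|s_k|^\beta h_k\to\infty,\qquad \int_{\set{|U(s_k)|\le h_k}}|U(s_k)|^qdx\to0 .
\end{equation}

Now take $I_k=[s_k,0]$ and $\lambda_k=L(s_k)$.
Let $u_k$ be the rescaling of $U$ by $\lambda_k$ at a time in $I_k$ where $\ell\ge\lambda_k/2$, and let $[t_k^-,t_k^+]$ be the rescaled interval.
By \eqref{E36} and \eqref{E37}, $\lambda_k\to\infty$ and $\lambda_k^{2\beta}h_k\to\infty$.
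For every $h>0$, \eqref{E37} and Chebyshev's inequality give
\[
|\set{|u_k(t_k^-)|>h}|\le o(1)\,h^{-q}+K^q(\lambda_k^{2\beta}h_k)^{-q}\to0 .
\]
Also $u_k(t_k^+)=\lambda_k^{2\beta}U(\lambda_k\,\cdot,0)\to0$ in measure, by \eqref{E33}.
So Lemma \ref{L31} applies and contradicts \eqref{E34}.
This proves \eqref{E32} in all cases.

\item[\textbf{Step 5)}]
Call $(x,t)$ an $\eta$-point if $|t|^\beta|U(x,t)|\ge\eta$.
We claim that for every $\eta>0$ there is $R_\eta$ such that any two $\eta$-points $(x,t)$ and $(x',t')$ with $2t\le t'\le t\le-R_\eta$ satisfy
\begin{equation}
\label{E38}
|x-x'|\le R_\eta|t|^{1/2}.
\end{equation}
Otherwise there are such pairs with $|x_k-x_k'|/|t_k|^{1/2}\to\infty$.
Rescale $U$ by $|t_k|^{1/2}$ at $(x_k,0)$ and at $(x_k',0)$.
By \eqref{E32} we obtain two limits $v$ and $v'$, defined for $t<0$.
Both satisfy \eqref{E32}, and each is nonzero at some time in $[-2,-1]$.
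Because the two centers move apart,
\begin{equation}
\label{E39}
\norm{v(t)}_q^q+\norm{v'(t)}_q^q\le K^q,\qquad t<0 .
\end{equation}
Both limits satisfy \eqref{E23} for $t\le-2$.
Interior estimates give $\norm{\nabla v'(t)}_\infty\lesssim|t|^{-\beta-1/2}$, so $\inf_{t\le-2}\norm{v'(t)}_q>0$.
On the other hand $v(\cdot,\cdot-2)\in\cA$, so $\sup_{t\le-2}\norm{v(t)}_q\ge K$.
This contradicts \eqref{E39}.

\item[\textbf{Step 6)}]
By \eqref{E23} there are $\eta_0>0$ and $\eta_0$-points $(x_k,-2^k)$ for all $k\ge0$.
Summing \eqref{E38} over consecutive $k$ gives $|x_k|\lesssim2^{k/2}$.
A second use of \eqref{E38} shows that every $\eta$-point with $|t|$ sufficiently large satisfies $|x|\le C_\eta|t|^{1/2}$.
Let $v_k$ be the rescaling of $U$ by $2^{k/2}$ at $(0,0)$.
A subsequence converges, locally uniformly for $t<0$, to a solution $v$ which satisfies \eqref{E29} and $v(-1)\ne0$.

It remains to find the limit of $v(t)$ as $t\to0$.
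Put $\nu=\beta\max\set{p-q,0}$; then $\nu<1$ because $q>1$.
Let $\varphi$ be a test function.
The $L^q$ bound and \eqref{E32} give $\int|v_k(t)|^p|\varphi|\,dx\le C_\varphi|t|^{-\nu}$.
By the equation,
\[
\Big|\int\big(v_k(t)-v_k(0)\big)\varphi\,dx\Big|\le C_\varphi\big(|t|+|t|^{1-\nu}\big).
\]
The functions $v_k(0)$ are bounded in $L^q$ and tend to zero in measure, so they tend to zero weakly.
Letting $k\to\infty$ and then $t\to0$, we see that $v(t)\to0$ in the sense of distributions.
Lemma \ref{L25} gives $v=0$, a contradiction.
\end{itemize}

Hence $\cA$ is empty, and Theorem \ref{MR1} is proved.

\section{Proof of Theorem \ref{MR2}}
\label{S4}

The deduction from Theorem \ref{MR1} is a standard rescaling argument, which we give in two steps.

\begin{itemize}
\item[\textbf{Step 1)}]
It suffices to prove that $t^\beta\norm{u(t)}_{L^\infty(\Omega)}\le C$ for $t<\min\set{1,T}$.
Translation in time then gives \eqref{E15}, and scaling removes the term $1$ when $\Omega=\R^n$.
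If \eqref{E16} failed, \eqref{E15} applied on an interval ending at $T$ would show that $u$ stays bounded.

Suppose that there is no such $C$.
Then there are bounded solutions $u_k$ in $\Omega\times(0,T_k]$, with $T_k\le1$ and $\norm{u_k(t)}_{L^q(\Omega)}\le M$, such that
\[
N_k=\sup_{0<t\le T_k}t^\beta\norm{u_k(t)}_{L^\infty(\Omega)}\to\infty .
\]
Choose $(x_k,t_k)$ with $t_k^\beta|u_k(x_k,t_k)|\ge N_k/2$.
Let $v_k$ be the rescaling of $u_k$ at this point by $\lambda_k=|u_k(x_k,t_k)|^{-1/(2\beta)}$.
Then $t_k/\lambda_k^2\to\infty$, $\lambda_k\to0$, and
\[
|v_k(0,0)|=1,\qquad |v_k|\le2^{\beta+1}\quad\text{for }-\frac{t_k}{2\lambda_k^2}\le t\le0 .
\]

\item[\textbf{Step 2)}]
The interior and boundary $W^{2,1}_s$ estimates for the Dirichlet problem for $\partial_t-a_j\Delta$ (see \cite{DHP}) show that the $v_k$ are locally uniformly H\"older continuous up to the boundary.
A subsequence converges to a bounded solution $v$ for $t\le0$, with $|v(0,0)|=1$ and with $L^q$ norm at most $M$.
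Either $v$ is defined on $\R^n$, or it is defined on a half-space and vanishes on the boundary.
In the second case $F$ is odd, so the odd reflection of $v$ solves \eqref{E12} on $\R^n$.
Both cases contradict Theorem \ref{MR1}.
\end{itemize}

Theorem \ref{MR2} follows.

\appendix

\section{Proof of Lemma \ref{L25}}
\label{SA}

The hypotheses of the lemma are invariant, with the same $\omega$, under rescaling at $(0,0)$.
An estimate at one time whose constants depend only on $\omega$ and the equation therefore holds, in scaled form, at all times.
We write
\[
\partial_tv_j-a_j\Delta v_j=f_j,\qquad |f_j|\lesssim|v|^p .
\]

\begin{itemize}
\item[\textbf{Step 1)}]
We first show that $v$ is bounded for $-4\le t<0$ outside a large ball.
This is a version of the nondegeneracy lemma of Giga--Kohn \cite{GK2}.
Let $0\le\chi\le1$ be smooth, equal to $0$ on $B_R$ and to $1$ outside $B_{R+1}$.
We have
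\[
(\partial_t-a_j\Delta)(\chi v_j)=\chi f_j-2a_j\divv(v_j\nabla\chi)+a_jv_j\Delta\chi .
\]
Hence $y(t)=\norm{\chi v(t)}_\infty$ satisfies
\begin{equation}
\label{A1}
y(t)\le C+C_1\int_{-4}^t\norm{\chi|v(s)|^p}_\infty ds+C\int_{-4}^t\frac{\norm{v(s)}_{L^\infty(|x|\ge R)}}{(t-s)^{1/2}}\,ds,
\end{equation}
where $C_1$ depends only on the equation.
Put $b_0=\min\set{\beta,1/(4p)}$.
By \eqref{E29}, for large $R$ we have $C_1|v|^{p-1}\le b_0/(2|t|)$ when $|x|\ge R$ and $-4\le t<0$.

Suppose that $|v|\lesssim|t|^{-b}$ in this region for some $b\ge b_0$, and put $b'=\max\set{b-\frac14,b_0}$.
Since $|s|^{-b}\le|t|^{-b'}(t-s)^{b'-b}$, inequality \eqref{A1} gives
\[
y(t)\le C|t|^{-b'}+\frac{b_0}2\int_{-4}^t\frac{y(s)}{|s|}\,ds ,
\]
and so $y(t)\lesssim|t|^{-b'}$.
We start from $b=\beta$ and increase $R$ by $1$ each time.
After finitely many repetitions $b=b_0$, and then both integrals in \eqref{A1} are bounded.

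By interior estimates, there is $R_0$ such that $v$ and $\nabla v$ are bounded and H\"older continuous on $\set{|x|\ge R_0}\times[-3,0]$.
There $v$ is locally of class $W^{2,1}_2$ up to $t=0$, and $v(x,0)=0$.

\item[\textbf{Step 2)}]
We show that, for some $\gamma>0$,
\begin{equation}
\label{A2}
|v(x,t)|\le C_\gamma|t|^{-\beta}\exp\Big(-\frac{|x|^2}{4\gamma|t|}\Big),\qquad x\in\R^n,\ t<0 .
\end{equation}
Let $a$ be one of the $a_j$.
For a small $\mu>0$ and $R\ge1/\mu$, put
\[
\alpha=\mu^2R^2,\qquad \Phi(x,t)=\alpha(t+3)^2-\mu|x|^2 .
\]
Then
\[
P:=e^\Phi(\partial_t-a\Delta)e^{-\Phi}=\partial_t-\partial_t\Phi-a(H+J),
\]
where $H=\Delta+4\mu^2|x|^2$ is symmetric and $J=4\mu x\cdot\nabla+2n\mu$ is antisymmetric.
We compute
\[
[P^*,P]=4\alpha+2|a|^2[H,J]=4\alpha+16|a|^2\mu\big(\Delta-4\mu^2|x|^2\big).
\]
For $w\in C_c^\infty(B_R\times(-3,0))$ this gives, in space-time $L^2$ norms,
\[
\norm{Pw}^2\ge4\alpha\norm{w}^2-16|a|^2\mu\big(\norm{\nabla w}^2+4\alpha\norm{w}^2\big).
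\]
Next take the real part of $\langle Pw,w\rangle$.
Since $\re a>0$, $|\partial_t\Phi|\le6\alpha$ and $|\langle Jw,w\rangle|\le4\alpha^{1/2}\norm{w}\norm{\nabla w}$, we find
\[
\norm{\nabla w}^2\le C\big(\alpha\norm{w}^2+\norm{Pw}^2\big),
\]
with $C$ depending only on $a$.
So we can fix $\mu\le1/32$ such that, for all $j$,
\begin{equation}
\label{A3}
\alpha\norm{e^\Phi z}^2\lesssim\norm{e^\Phi(\partial_t-a_j\Delta)z}^2 .
\end{equation}
By density this holds for all $z\in W^{2,1}_2$ which have compact support in $B_R\times(-3,0]$ and vanish at $t=0$.

Let $|x_0|=2R$ be large.
Let $\zeta$ be a cut-off function supported in $B_R\times(-3,0]$ and equal to $1$ on $B_{R/2}\times[-2,0]$.
Apply \eqref{A3} to $z=\zeta\,v_j(x_0+\cdot,\cdot)$ and sum over $j$.
By Step 1, $|f_j|\lesssim|v|$ in this region, so the terms $\zeta f_j$ are absorbed for large $\alpha$.
Wherever $\zeta\ne1$ we have $\Phi\le\alpha$, because $9\alpha-\mu R^2/4\le\alpha$.
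On $B_1\times[-\frac32,0]$ we have $\Phi\ge2\alpha$.
Therefore
\[
\norm{v}_{L^2((x_0+B_1)\times(-3/2,0))}\lesssim R^{n/2}e^{-\mu^2R^2}.
\]
With the H\"older bound of Step 1 this gives $|v(x_0,-1)|\lesssim e^{-c|x_0|^2}$, and \eqref{A2} follows by scaling.

\item[\textbf{Step 3)}]
We show that \eqref{A2} holds for every $\gamma>0$.
Assume that it holds for one value $\gamma$, and put $\gamma_1=\gamma/p$.
Fix $j$, and write $a=a_j$ and $\xi=\eta+i\kappa\in\C^n$.
The spatial Fourier transforms of $v_j$ and $f_j$ are entire in $\xi$, and
\begin{equation}
\label{A4}
|\hat v_j(\xi,s)|\lesssim|s|^{\frac n2-\beta}e^{\gamma|\kappa|^2|s|},\qquad
|\hat f_j(\xi,s)|\lesssim|s|^{\frac n2-\beta-1}e^{\gamma_1|\kappa|^2|s|}.
\end{equation}
They satisfy $\partial_s\hat v_j+a(\xi\cdot\xi)\hat v_j=\hat f_j$.
Note that $\frac n2>\beta$, because $q>1$.
Integrating over $(-1,0)$, we get
\begin{equation}
\label{A5}
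\hat v_j(\xi,-1)=-\int_{-1}^0e^{(s+1)a\,\xi\cdot\xi}\hat f_j(\xi,s)\,ds,\qquad \xi\in\C^n .
\end{equation}
For real $\xi\ne0$ we may instead integrate over $(-\infty,-1)$, which gives
\begin{equation}
\label{A6}
\hat v_j(\xi,-1)=\int_{-\infty}^{-1}e^{(s+1)a\,\xi\cdot\xi}\hat f_j(\xi,s)\,ds .
\end{equation}
Put
\[
D(\xi)=\re(a\,\xi\cdot\xi)-\gamma_1|\kappa|^2=(\re a)|\eta|^2-2(\im a)\,\eta\cdot\kappa-(\re a+\gamma_1)|\kappa|^2 .
\]
By \eqref{A4}, the right side of \eqref{A6} is holomorphic on $\set{D>0}$.
If $D(\eta+i\kappa)>0$, then $\eta\ne0$, and the concave function $\tau\mapsto D(\eta+i\tau\kappa)$ is positive on $[0,1]$.
So each component of $\set{D>0}$ contains a nonempty open subset of $\R^n\setminus\set{0}$.
By analytic continuation, \eqref{A6} holds on all of $\set{D>0}$.

Use \eqref{A5} where $D\le1$ and \eqref{A6} where $D>1$.
In both formulas the integrand is at most $Ce^{\gamma_1|\kappa|^2}e^{(s+1)D}|s|^{n/2-\beta-1}$.
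Hence
\[
|\hat v_j(\xi,-1)|\lesssim e^{\gamma_1|\kappa|^2},\qquad \xi\in\C^n .
\]
Let $0<\delta<1/2$.
We have $\re(a\,\xi\cdot\xi)\ge\frac12(\re a)|\eta|^2-C_2|\kappa|^2$, with $C_2$ depending only on $A$.
Shifting the contour in the inversion formula, we obtain
\[
|e^{\delta a\Delta}v_j(-1)(x)|\le C_\delta\inf_{\kappa\in\R^n}e^{-x\cdot\kappa+(\gamma_1+C_2\delta)|\kappa|^2}=C_\delta\exp\Big(-\frac{|x|^2}{4(\gamma_1+C_2\delta)}\Big).
\]
For $-1\le s\le-1+\delta$ we have $|f_j|\lesssim e^{-|x|^2/(4\gamma_1)}$.
So the Duhamel integral over this interval obeys the same bound, once $C_2$ is enlarged.
This estimates $v(\cdot,-1+\delta)$, and by scaling \eqref{A2} holds with $(\gamma_1+C_2\delta)/(1-\delta)$ in place of $\gamma$.
For small $\delta$ this number is less than $\gamma/\sqrt p$.
Repeating the argument proves the claim.
By interior estimates, $|t|^{1/2}\nabla v$ also satisfies \eqref{A2} for every $\gamma$.

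\item[\textbf{Step 4)}]
We finish with an estimate with linear weights, of the kind used by Kenig--Ponce--Vega \cite{KPV}.
Fix a unit vector $\mathbf e$ and $c>0$.
Put $\psi(x,t)=\mathbf e\cdot x+ct$ and
\[
\Theta(h)=\int_{-\infty}^0\ \sup_{\set{x:\,\psi(x,t)\ge h}}|v(x,t)|^{p-1}dt,\qquad h>0 .
\]
On $\set{\psi\ge h}$ we have $|x|\ge h+c|t|$.
By \eqref{A2} and dominated convergence, $\Theta$ is finite and continuous, and it tends to zero as $h\to\infty$.

Let $\chi$ be smooth, equal to $0$ on $(-\infty,h/2]$ and to $1$ on $[h,\infty)$.
For $N\ge1$ put $w=e^{N(\psi-h)}\chi(\psi)v$.
By \eqref{A2} with $\gamma<c/(4N)$, the norm $\norm{w(t)}_2$ is bounded, and it tends to zero both as $t\to-\infty$ and as $t\to0$.
Moreover
\[
\partial_tw_j=\big(Nc+a_j(\nabla-N\mathbf e)^2\big)w_j+g_j ,
\]
where
\[
|g_j|\le C|v|^{p-1}|w|\,1_{\set{\psi\ge h}}+C_h\big(|v|^p+|v|+|\nabla v|\big)1_{\set{h/2\le\psi<h}} .
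\]
The last term does not depend on $N$ and belongs to $L^1_tL^2_x$.

The operator acting on $w_j$ is a Fourier multiplier.
At frequencies where the real part of its symbol is negative we solve the equation forward from $t=-\infty$.
At the other frequencies we solve it backward from $t=0$.
In both cases the propagator has modulus at most $1$, so $\sup_t\norm{w_j(t)}_2\le\int_{-\infty}^0\norm{g_j(t)}_2\,dt$.
Summing over $j$, we get
\[
\sup_t\norm{w(t)}_2\le C_3\Theta(h)\sup_t\norm{w(t)}_2+C_h ,
\]
where $C_3$ depends only on the equation.

If $C_3\Theta(h)\le1/2$, then $w$ is bounded in $L^2$ uniformly in $N$.
Letting $N\to\infty$ gives $v=0$ on $\set{\psi>h}$, and hence $\Theta(h)=0$.
So the continuous function $\Theta$ takes no value in $(0,1/(2C_3)]$.
As it tends to zero at infinity, it vanishes identically.
Thus $v=0$ on $\set{\mathbf e\cdot x>c|t|}$.
Since $\mathbf e$ and $c$ were arbitrary, $v=0$.
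\end{itemize}

Lemma \ref{L25} is proved.

\end{document}
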